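\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}
\numberwithin{prop}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[The multiplier theorem in several variables]{The Beurling--Malliavin multiplier theorem fails in several variables. Critical regularity and application to entire functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On the real line, the Beurling--Malliavin theorem implies that if a weight with Lipschitz logarithm majorizes one nonzero band-limited function, then it majorizes nonzero functions with arbitrarily small spectrum. We prove that this is false in every dimension $d\ge2$. As an application, we construct an entire function that is a quotient of Fourier transforms of test functions but has no multiplier of small type, so the other form of the theorem fails too. We also find the critical regularity. For weights whose logarithm is of class $C^s$ on spheres, in a scale-invariant sense, the statement is false if $s<2$ and true if $s>2$. The counterexample is carried by thin tubes around a lattice of lines. The positive result rests on an inequality for nested convex bodies, which we prove by Morse theory.
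\end{abstract}
\maketitle

\section{Introduction}
\subsection{Presentation of the problem}
This paper studies what remains of the Beurling--Malliavin multiplier theorem in several variables. On the line, the theorem produces functions with a prescribed decay and an \emph{arbitrarily small} spectrum. The second property matters in applications. For instance, in the moment method the length of the spectrum is the control time \cite{Lissy}.

We begin with some notation. We set $\hat f(\xi)=\int_{\R^d}e^{-ix\cdot\xi}f(x)dx$. For $\sigma>0$, $PW_\sigma$ is the space of $f\in L^2(\R^d)$ such that $\hat f$ is supported in $\{|\xi|\le\sigma\}$. Points of $\C^d$ are written $z=x+iy$. Every $f\in PW_\sigma$ is entire and satisfies $|f(z)|\le e^{\sigma|y|}\sup_{\R^d}|f|$. We write weights as $e^{-\Omega}$ with $\Omega:\R^d\to[0,+\infty)$, and we define the \emph{critical type}
$$\sigma(\Omega)=\inf\{\sigma>0:\ \text{some nonzero }f\in PW_\sigma\text{ satisfies }|f|\le e^{-\Omega}\text{ on }\R^d\},$$
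with $\inf\emptyset=+\infty$. The theorem of Beurling and Malliavin \cite{BM} has two forms.

\begin{thm}[Beurling--Malliavin]\label{BM}
Let $d=1$.
\begin{enumerate}
\item If $\Omega\ge0$ is Lipschitz and $\int_\R\Omega(t)(1+t^2)^{-1}dt<\infty$, then $\sigma(\Omega)=0$.
\item Let $F$ be entire, of exponential type, with $\int_\R\log^+|F(t)|(1+t^2)^{-1}dt<\infty$. Then for every $\sigma>0$ there are compactly supported measures $\mu,\nu$ such that $F=\hat\mu/\hat\nu$ and $\supp\nu\subset[-\sigma,\sigma]$.
\end{enumerate}
\end{thm}

In both statements the logarithmic integral has to converge as soon as the conclusion holds for a single finite $\sigma$. Hence Theorem \ref{BM} contains two assertions that make sense in any dimension.
\begin{itemize}
\item[(A)] If $\Omega\ge0$ is Lipschitz, then $\sigma(\Omega)\in\{0,+\infty\}$.
\item[(B)] If an entire function equals $\hat\mu/\hat\nu$ with $\mu,\nu$ compactly supported, then it has such a representation with $\supp\nu$ arbitrarily small.
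\end{itemize}
H\"ormander observed that no analogue of the Beurling--Malliavin theorems was known for $d>1$ (see the account in \cite[Introduction]{Vas}). Assertions (A) and (B) do not depend on guessing a substitute for the logarithmic integral. They would follow from any analogue of Theorem \ref{BM} whose size condition is necessary for the existence of some multiplier. We show that both are false.

Let $\Sp$ be the unit sphere of $\R^d$. For $s\ge1$, consider the condition
\begin{equation}\tag{$H_s$}
\sup_{r\ge1}\ r^{-1}\|\Omega(r\,\cdot)\|_{C^s(\Sp)}<\infty .
\end{equation}
It involves only angular derivatives.

\begin{thm}\label{th:A}
Let $d\ge2$. There is a Lipschitz function $\Omega\ge0$ on $\R^d$, satisfying $(H_s)$ for every $s<2$, such that
$$0<\sigma(\Omega)<+\infty .$$
\end{thm}

\begin{thm}\label{th:B}
Let $d\ge2$. There are $\sigma_1>0$ and an entire function $F$ of exponential type on $\C^d$ with the following properties.
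\begin{enumerate}
\item $F=\hat\mu/\hat\nu$ for some $\mu,\nu\in C_c^\infty(\R^d)$.
\item If $F=\hat\mu/\hat\nu$ for compactly supported distributions $\mu$ and $\nu\ne0$, then no ball of radius $\sigma_1$ contains $\supp\nu$.
\end{enumerate}
\end{thm}

Our third result shows that the exponent $2$ in Theorem \ref{th:A} is the critical one.

\begin{thm}\label{th:C}
Let $d\ge2$, and let $\Omega\ge0$ be a Lipschitz function satisfying $(H_s)$ for some $s>2$. Then $\sigma(\Omega)\in\{0,+\infty\}$.
\end{thm}

\begin{rem}
\begin{enumerate}
\item Since $\sigma(\Omega(\lambda\,\cdot))=\lambda\sigma(\Omega)$, every positive number is the critical type of a Lipschitz function on $\R^d$ when $d\ge2$.
\item In the radial direction, Theorem \ref{th:C} only requires the Lipschitz regularity of Theorem \ref{BM}.
\item We do not settle the endpoint $s=2$.
\end{enumerate}
\end{rem}

Here is the idea behind Theorem \ref{th:A}. At each scale of a sparse sequence, $\Omega$ is carried by very thin tubes around a lattice of lines that pass close to the origin. If the type of $f$ is large, then $\log|f|$ has enough Laplacian across these lines to place an approximate zero on each of them, and this costs almost nothing. If the type is small, then $f$ must also be small between the lines. The first costs are summable over the scales and the second are not.

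\subsection{State of the art}
We refer to \cite{Koosis,MNH} for the one-dimensional theory. Effective versions of Theorem \ref{BM} were obtained by Jin and Zhang \cite{JZ} under a condition on the Hilbert transform of $\Omega$, and by Lissy \cite{Lissy} for H\"older continuous $\Omega$. The last paper, which points to the difficulty of the general Lipschitz case, was the starting point of this work.

In several variables, Vasilyev \cite{Vas} extended the first part of Theorem \ref{BM} to radial weights and deduced a sufficient condition for nonradial ones. Bergman \cite{Berg} simplified the proof and obtained the radial version of the second part. Wei \cite{Wei} characterized the weights that admit radial multipliers. In his proof of the fractal uncertainty principle in higher dimensions, Cohen \cite[Theorem 1.4]{Cohen} treated functions $\Omega$ that are symbols of order one up to three derivatives and satisfy a growth condition along rays. For every $\sigma>0$ he obtained a nonzero $f\in PW_\sigma$ with $|f|\le Ce^{-c\sigma\Omega}$. Such weights have finite critical type, so Theorem \ref{th:C} replaces $e^{-c\sigma\Omega}$ by $e^{-\Omega}$. We know of no earlier Lipschitz weight with positive and finite critical type.

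As in \cite{Cohen}, we construct plurisubharmonic (psh) functions first and entire functions afterwards. The rest of this section collects the tools for doing so. Unless stated otherwise, $C$ and $c$ denote positive constants that depend only on $d$ and may change from line to line.

\subsection{The Poisson transform along lines}
For a function $q\ge0$ on $\R^d$, we use Cohen's extension operator
\begin{equation}\label{E}
Eq(z)=\frac1\pi\int_\R\frac{q(x+ty)}{1+t^2}dt=\frac{|y|}{\pi}\int_{\ell_z}\frac{q(x')}{|x'-z|^2}\,|dx'| ,
\end{equation}
where, in the second expression, $y\neq0$ and $\ell_z$ is the line $x+\R y$. We have $Eq=q$ on $\R^d$. For $d=1$, $Eq$ is the Poisson extension of $q$ to both half-planes. The next lemma is essentially contained in \cite{Cohen}.

\begin{lem}\label{l:E}
Let $q\ge0$ be smooth, supported in $\{R/2\le|x|\le4R\}$, with $\|D^2q\|_\infty\le1/R$. Then $C|y|-Eq$ is continuous and psh on $\C^d$, and
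\begin{equation}\label{Eest}
Eq(z)\le\frac{CR^2|y|}{|z|^2}\ \text{ if }|z|\ge8R,\qquad
Eq(z)\asymp\frac{|y|}{R^2}\int_{\ell_z}q\ \text{ if }|z|\le\frac R4 .
\end{equation}
\end{lem}
\begin{proof}
Continuity and \eqref{Eest} follow from \eqref{E}, since $q\le CR$. Let $y\ne0$. As $x+ty$ is the real part of $(1-it)z$, the complex Hessian of $Eq$ at $z$ is
$$H=\frac1{4\pi}\int_\R D^2q(x+ty)\,dt .$$
We have $Hy=0$ and $\|H\|\le C/|y|$. The complex Hessian of $|y|$ is $(4|y|)^{-1}$ times the orthogonal projection on $y^\perp$. Hence $C|y|-Eq$ is psh outside $\R^d$.

For $\theta\in\Sp$ we have $|q(x+t\theta)+q(x-t\theta)-2q(x)|\le C\min(t^2/R,R)$, which gives $|Eq(z)-q(x)|\le C|y|$. After increasing $C$, we get $C|y|-Eq(z)\ge|y|-q(x)$, with equality on $\R^d$. Since $q$ is smooth, the submean inequality holds on small circles centred at real points.
\end{proof}

We fix a smooth radial function $\chi$ with values in $[0,1]$, equal to $1$ on $\{1\le|x|\le2\}$ and supported in $\{1/2\le|x|\le4\}$. For $\theta\in\Sp$ we set
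$$q_\theta(x)=\chi(x)\operatorname{dist}(x,\R\theta)^2 .$$
With $\hat y=y/|y|$, the second estimate in \eqref{Eest} gives
\begin{equation}\label{qth}
Eq_\theta(z)\le C\eps^2|y|\qquad\text{if }|z|\le\eps\le1/4\text{ and }|\hat y-\theta|\le\eps .
\end{equation}

\subsection{From local plurisubharmonic functions to multipliers}
Our first lemma glues functions that have been built at well separated scales.

\begin{lem}\label{l:glue}
Let $\tau>0$ and $0<a_1<b_1<a_2<b_2<\cdots$, with $\sum_j(b_{j-1}/a_j)^2<\infty$. Let $p_1\le p_2\le\dots\le\tau|\cdot|$ be seminorms on $\R^d$, and let $\rho$ be a function on $\C^d$ with $0\le\rho(z)\le\tau|y|$. Assume that $W_j\le0$, that $\rho+W_j$ is psh on $\C^d$, and that
$$W_j(z)\ge p_j(y)-p_{j+1}(y)\ \text{ if }|z|\le a_j,\qquad W_j(z)\ge-\tau|y|\ \text{ if }|z|\ge b_j .$$
Then there is a psh function $u\le C\tau|y|$ with $u(0)=0$ such that, for all large $j$, $u(x)\le W_j(x)$ for $x\in\R^d$ with $a_j\le|x|\le b_j$.
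\end{lem}
\begin{proof}
Let $D_j(z)=C_1R\,E\chi(z/R)$ with $R=16b_{j-1}$. By Lemma \ref{l:E}, for suitable $C_1,C_2$ and large $j$, the function $C_2|y|-D_j$ is psh and
$$D_j\ge|y|\ \text{ if }|z|\le4b_{j-1},\qquad D_j\le\eps_j|y|\ \text{ if }|z|\ge a_j/4,$$
where $\eps_j=C(b_{j-1}/a_j)^2$. We discard finitely many indices so that this holds for all $j\ge j_0$, together with $a_j\ge16b_{j-1}$ and $\sum_{j\ge j_0}\eps_j\le1/2$. The functions
$$u_j=\rho+W_j+p_{j+1}(y)+4\tau\Big(C_2|y|-D_j+|y|\sum_{i=j_0}^j\eps_i\Big)$$
are psh. For $b_{j-1}\le|z|\le4b_{j-1}$ we have
$$u_j-u_{j-1}\le\big(2\tau+4\tau(-1+\eps_{j-1}+\eps_j)\big)|y|\le0,$$
whereas for $a_j/4\le|z|\le a_j$,
$$u_j-u_{j-1}\ge W_j+p_{j+1}(y)-p_j(y)+4\tau(\eps_j|y|-D_j)\ge0 .$$
Let $u=u_{j_0}$ for $|z|\le2b_{j_0}$. For $j>j_0$, let $u=\max(u_{j-1},u_j)$ for $2b_{j-1}\le|z|\le a_j/2$, and $u=u_j$ for $a_j/2\le|z|\le2b_j$. The two definitions agree near each separating sphere, so $u$ is psh. The other properties are immediate.
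\end{proof}

To pass to entire functions, we use a case of Ohsawa's extension theorem \cite{Oh}: if $\varphi$ is psh on $\C^d$ and $\varphi(0)=0$, there is an entire function $F$ such that
\begin{equation}\label{OT}
F(0)=1,\qquad\int_{\C^d}|F|^2e^{-\varphi}(1+|z|^2)^{-d-1}\le C .
\end{equation}

\begin{lem}\label{l:OT}
Let $\Omega\ge0$ be $L$-Lipschitz. Assume that $u$ is psh, $u(0)=0$, $u\le\sigma|y|$, and $u(x)\le-\Omega(x)$ for real $x$ with $|x|\ge R$. Then there is $f\in PW_{3\sigma}$ with $|f|\le e^{-\Omega}$ on $\R^d$ and $f(0)\ne0$. If $\sigma,L\le1$, one can have
$$|f(0)|\ge c\,\sigma^{d+1}\exp\Big(-\max_{|x|\le R}\Omega(x)\Big).$$
\end{lem}
\begin{proof}
Replacing $\Omega$ by $(\Omega-\max_{|x|\le R}\Omega)^+$, we may assume $u\le-\Omega$ on all of $\R^d$. The subharmonic function $\lambda\mapsto u(x+\lambda y)-\sigma|y|\Im\lambda$ is nonpositive in the upper half-plane. It is at most $-(\Omega(x)-L|y|)^+$ on $[-1,1]$, which has harmonic measure $1/2$ at $i$. Hence $2u(z)\le(2\sigma+L)|y|-\Omega(x)$.

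Take $F$ as in \eqref{OT} with $\varphi=4u$. The submean inequality on unit balls gives
$$|F(z)|\le C'(1+|z|)^{d+1}e^{2\sigma|y|},\qquad|F(x)|\le C'(1+|x|)^{d+1}e^{-\Omega(x)},$$
with $C'=Ce^{2\sigma+2L}$. Let $\Psi\in PW_1$ be a fixed Schwartz function with $\Psi(0)=1$. A suitable multiple of $F(z)\Psi(\sigma z)$ has all the required properties.
\end{proof}

\section{A weight with positive and finite critical type}\label{s:ex}
\subsection{The weight at one scale}
Until Subsection \ref{ss:A}, $d=2$. Let $N\ge4$ and $n$ be integers, and set
$$\delta=\frac{2\pi}n,\qquad h=N^2\delta^2,\qquad w=\delta e^{-N^2}.$$
We assume that $N\delta\le1/100$. With $e_j=(\cos j\delta,\sin j\delta)$, consider the lines
$$\ell_{j,m}=\{x\in\R^2:\ x\cdot e_j=m\delta\},\qquad0\le j<n,\quad N\le m<2N .$$
By mollifying an indicator function, we get a smooth $\psi:\R^2\to[0,1]$ that equals $1$ within distance $w$ of the union of these lines, vanishes beyond distance $3w$, and satisfies $\|\psi\|_{C^2}\le Cw^{-2}$. We define
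$$\omega=h\chi\psi .$$
By interpolation, for $1\le s\le2$,
\begin{equation}\label{reg}
\|\omega\|_{C^s}\le C_shw^{-s}=C_sN^2e^{sN^2}\delta^{2-s}.
\end{equation}

A psh function $u$ that is at most $-\omega$ on $\R^2$ must have a smaller slope $u/|y|$ near the origin than far from it. The next two propositions show that this loss is of order $h$ when the slope is small, but need not exceed $Ch/N$ when it is large.

\subsection{The loss for a small type}
The size of $w$ is chosen so that a lattice of $N^2$ discs of radius $w$ and spacing $\delta$ has a capacity comparable to that of the square it spans. This is the critical scaling known from the homogenization of perforated domains \cite{CM}.

\begin{prop}\label{p:small}
There is a numerical constant $c_0>0$ with the following property. Let $0\le\kappa\le c_0$, and let $u$ be psh on $\C^2$, with $u\le-\omega$ on $\R^2$ and $u\le\kappa|y|$ for $|z|\le10$. Then
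$$u(z)\le(\kappa-c_0h)|y|\qquad\text{for }|z|\le\delta .$$
\end{prop}
\begin{proof}
\emph{Step 1: near the complexified lines.} Suppose that $z_*\cdot e_j=m\delta$ for one of our pairs $(j,m)$, with $|z_*|\le2$ and $|y_*|\ge1/2$. We claim that
\begin{equation}\label{st1}
u(z)\le\kappa|y|-ch\qquad\text{if }|z-z_*|\le w/100 .
\end{equation}
Indeed, $t\mapsto x_*+t\hat y_*$ parametrizes $\ell_{j,m}$, and for $|t|\le4$ the point $x+t\hat y$ is within distance $w$ of $x_*+t\hat y_*$. So $\omega(x+t\hat y)=h$ for $t$ in a subset of $[-4,4]$ of measure at least $1$. The subharmonic function $u(x+\lambda\hat y)-\kappa\Im\lambda$ is nonpositive in the half-disc $\{|\lambda|<6,\ \Im\lambda>0\}$, and at most $-h$ on that subset. The subset has harmonic measure at least $c$ at $i|y|$, which proves \eqref{st1}.

\emph{Step 2: across the lines.} Let $\theta\in\Sp$, let $x_0\in\R^2$ with $|x_0|\le\delta$, and let $|\zeta|=1$ with $\Im\zeta\ge1/2$. Put $z_0=x_0+\zeta\theta$, and let $\theta^\perp$ be a unit vector orthogonal to $\theta$. For $\lambda$ in the disc $\Delta=\{|\lambda|<8N\delta\}$, the imaginary part of $z_0+\lambda\theta^\perp$ has length at most $\Im\zeta+|\lambda|^2\le\Im\zeta+64h$. Hence
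$$V(\lambda)=u(z_0+\lambda\theta^\perp)-\kappa(\Im\zeta+64h)$$
is subharmonic and nonpositive in $\Delta$.

Choose $N$ indices $j$ such that $e_j=\cos\varphi_j\,\theta^\perp+\sin\varphi_j\,\theta$ with $|\varphi_j|\le N\delta$. The equation $(z_0+\lambda\theta^\perp)\cdot e_j=m\delta$ has the solution
$$\lambda_{j,m}=\frac{m\delta-x_0\cdot e_j}{\cos\varphi_j}-\zeta\tan\varphi_j .$$
These $N^2$ points have modulus at most $4N\delta$. They are $\delta/2$-separated: compare imaginary parts for different $j$, and real parts for the same $j$. By \eqref{st1}, $V\le-ch$ on the closed discs $\Delta_{j,m}$ of centre $\lambda_{j,m}$ and radius $w/100$.

Let $G$ be the Green function of $\Delta$, so that $0\le G(\lambda,\mu)\le\log(16N\delta/|\lambda-\mu|)$, and let $\Gamma=\sum_{j,m}G(\cdot,\lambda_{j,m})$. Then $\Gamma(0)\ge N^2\log2$. On $\partial\Delta_{j,m}$, the term of index $(j,m)$ is at most $N^2+\log(1600N)$. By separation, the sum of the other terms is at most
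$$C\sum_{l=1}^{CN}l\log(CN/l)\le CN^2 .$$
The maximum principle gives $V\le-ch\,\Gamma/N^2$ outside the small discs. Therefore $V(0)\le-c_1h$ for a numerical $c_1>0$. If $\kappa\le c_1/128$, we obtain
\begin{equation}\label{st2}
u(x_0+\zeta\theta)\le\kappa\Im\zeta-c_1h/2 .
\end{equation}

\emph{Step 3: towards the origin.} The function $\zeta\mapsto u(x_0+\zeta\theta)-\kappa\Im\zeta$ is subharmonic and nonpositive in the upper half of the unit disc. It satisfies \eqref{st2} on a fixed arc, whose harmonic measure at $it$ is at least $ct$ for $0<t\le1/2$. Thus $u(x_0+it\theta)\le(\kappa-ch)t$ for such $t$.
\end{proof}

\subsection{The loss for a large type}
\begin{prop}\label{p:large}
There are a numerical constant $C_0$ and a function $W\le0$ on $\C^2$ such that $C_0|y|+W$ is psh, $W\le-\omega$ on $\R^2$, and
$$W(z)\ge-C_0\frac hN|y|\ \text{ if }|z|\le\delta,\qquad W(z)\ge-C_0|y|\ \text{ if }|z|\ge8 .$$
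\end{prop}
\begin{proof}
Let $\chi_1:\R\to[0,1]$ be smooth, supported in $[-1,1]$ and equal to $1$ on $[-1/2,1/2]$. Set
$$v_0(t)=\chi_1(t)\log\frac1{|t|},\qquad v(t)=\sum_{m=N}^{2N-1}v_0(t-m).$$
For $\eta\in\C$, the function $Ev_0(\eta)+\log|\eta|$ is the Poisson extension of the smooth function $(1-\chi_1(t))\log|t|$. So the Laplacian of $-Ev_0$ is a positive point mass at $0$ plus a measure on $\R$ with locally bounded density. By \eqref{E}, this density is $O(t^{-2})$ at infinity. Summing over $m$, we find $C_1$, independent of $N$, such that $C_1|\Im\eta|-Ev(\eta)$ is subharmonic on $\C$. Formula \eqref{E} also gives
\begin{equation}\label{Ev}
Ev(\eta)\le\frac CN|\Im\eta|\qquad\text{for }|\eta|\le1 .
\end{equation}

Next, let $P(y)=\delta\sum_{j=0}^{n-1}|y\cdot e_j|$. The $l$-th Fourier coefficient of $|\cos|$ is $O(l^{-2})$, hence
\begin{equation}\label{poly}
\big|P(y)-4|y|\big|\le C_2\delta^2|y| .
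\end{equation}

For $\theta\in\Theta=\{e_0,\dots,e_{n-1}\}$, let $J_\theta=\{j:|e_j\cdot\theta|\le9N\delta\}$. This set has at most $CN$ elements. Define
$$W_\theta(z)=-2\delta^2\sum_{j\in J_\theta}Ev\Big(\frac{z\cdot e_j}\delta\Big)-Eq_\theta(z),\qquad
\widetilde W=\max\Big(\max_{\theta\in\Theta}W_\theta,\,-hE\chi\Big).$$
By the above and Lemma \ref{l:E}, $\widetilde W+2C_1P(y)+C|y|$ is psh.

We check that $\widetilde W\le-\omega$ on $\R^2$. Clearly $-h\chi\le-\omega$. Let $\theta\in\Theta$ and $\omega(x)>0$. If $\operatorname{dist}(x,\R\theta)\ge N\delta$, then $q_\theta(x)\ge h\chi(x)\ge\omega(x)$. Otherwise $|x\cdot\theta|\ge1/3$. Choose $(j,m)$ with $|x\cdot e_j-m\delta|\le3w$. Then
$$|x\cdot\theta|\,|\theta\cdot e_j|\le|x\cdot e_j|+N\delta\le3N\delta,$$
so that $j\in J_\theta$. Moreover $2\delta^2v(x\cdot e_j/\delta)\ge2\delta^2(N^2-\log3)\ge h$. In both cases $W_\theta(x)\le-\omega(x)$.

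Now let $|z|\le\delta$ and $y\ne0$, and choose $\theta\in\Theta$ with $|\hat y-\theta|\le\delta$. For $j\in J_\theta$ we have $|y\cdot e_j|/\delta\le10N|y|$, so \eqref{Ev} gives $Ev(z\cdot e_j/\delta)\le C|y|$. Together with \eqref{qth}, this yields
$$\widetilde W(z)\ge W_\theta(z)\ge-CN\delta^2|y|=-C\frac hN|y| .$$
The same bound is clear for $y=0$. For $|z|\ge8$ we have $\widetilde W\ge-hE\chi\ge-C|y|$. In view of \eqref{poly}, the function
$$W=\widetilde W+2C_1\big(P(y)-(4+C_2\delta^2)|y|\big)$$
has all the required properties.
\end{proof}

\subsection{Proof of Theorem \ref{th:A}}\label{ss:A}
For large $k$, let $\omega_k,\delta_k,h_k$ correspond to
$$N_k=\lfloor(\log k)^{1/3}\rfloor,\qquad n_k=\lceil N_k\sqrt{k\log k}\,\rceil .$$
Then $\delta_k=k^{-1/2+o(1)}$, $e^{N_k^2}=k^{o(1)}$ and $h_k\asymp1/(k\log k)$. In particular,
\begin{equation}\label{sums}
\sum_kh_k=+\infty,\qquad\sum_k\frac{h_k}{N_k}<+\infty .
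\end{equation}
Let $R_k=(k!)^2$. Writing $x=(x',x'')\in\R^2\times\R^{d-2}$, we set
$$\Omega(x)=\sum_{k\ge k_0}R_k\,\omega_k(x'/R_k)\,\chi_1(|x''|/R_k),$$
with $\chi_1$ as in the previous proof. The terms are supported in the disjoint shells $R_k/2\le|x|\le5R_k$. By \eqref{reg}, $\|\omega_k\|_{C^s}\to0$ for each $s<2$. So $(H_s)$ holds for all $s<2$, and $\Omega$ is $\frac12$-Lipschitz if $k_0$ is large.

\emph{The critical type is finite.} Assume first that $d=2$. Let $W^{(k)}$ be given by Proposition \ref{p:large} for $\omega_k$. We apply Lemma \ref{l:glue} with $\rho=C_0|y|$ and
$$W_k(z)=R_kW^{(k)}(z/R_k),\quad a_k=\delta_kR_k,\quad b_k=8R_k,\quad p_k(y)=C_0|y|\sum_{k_0\le i<k}\frac{h_i}{N_i}.$$
Its hypotheses hold for $\tau$ large enough, by \eqref{sums} and because $b_{k-1}/a_k=O(1/k)$. We obtain a psh function $u\le C\tau|y|$ with $u(0)=0$ and $u\le-\Omega$ on $\R^2$ outside a ball. Lemma \ref{l:OT} gives a nonzero band-limited $f_2$ with $|f_2|\le e^{-\Omega}$. For $d>2$, take $f_2(x')g(x'')$, where $g\in PW_1$ is nonzero and $|g|\le1$.

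\emph{The critical type is positive.} Suppose that $f\in PW_{c_0}$ is nonzero and $|f|\le e^{-\Omega}$. Fix $x''$ such that $f(\cdot,x'')\not\equiv0$. On $\C^2$, let $u=\log|f(\cdot,x'')|$ and
$$\kappa(R)=\sup\{u^+(z)/|y|:\ |z|\le R,\ y\ne0\}.$$
This function is nondecreasing and at most $c_0$. It is positive for large $R$. Otherwise $f(\cdot,x'')$ would be bounded on $\C^2$, hence constant, hence zero because $f$ tends to $0$ at infinity in $\R^d$.

For large $k$, Proposition \ref{p:small} applies to $u(R_k\,\cdot)/R_k$ with $\kappa=\kappa(10R_k)$. Since $\kappa(\delta_kR_k)>0$ and $10R_{k-1}\le\delta_kR_k$, it gives
$$\kappa(10R_{k-1})\le\kappa(\delta_kR_k)\le\kappa(10R_k)-c_0h_k .$$
By \eqref{sums}, $\kappa$ is unbounded, a contradiction. Thus $\sigma(\Omega)\ge c_0$. \qed

\section{Application to quotients of Fourier transforms}
In this section we prove Theorem \ref{th:B}. On the line, Koosis showed that the two forms of Theorem \ref{BM} are equivalent (see \cite{Koosis}). We use the same classical peak functions,
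$$\Phi_A(z)=\cos\sqrt{z\cdot z-A^2},\qquad A\ge0 .$$
They are entire and $\Phi_A(0)=\cosh A$. On $\R^d$ we have $|\Phi_A(x)|\le e^A$, and $|\Phi_A(x)|\le1$ for $|x|\ge A$. In any dimension,
\begin{equation}\label{sqrt}
|\Im\sqrt{z\cdot z}|\le|y| ,
\end{equation}
because $2(\Im\sqrt{z\cdot z})^2=|z\cdot z|-|x|^2+|y|^2$. Applying this to $(z,iA)$ gives $|\Phi_A(z)|\le e^{|y|+A}$.

\subsection{Construction of the entire function}
Let $\Omega$ be the function of Subsection \ref{ss:A}. It is $\frac12$-Lipschitz and $\Omega(0)=0$. For $n\in\Z^d$ let $\alpha_n=c(1+|n|)^{-d-1}$, with $\sum\alpha_n<1$. For complex numbers $\xi_n$ of modulus $1$, set
$$F(z)=\sum_{n\in\Z^d}\xi_n\alpha_n\Phi_{\Omega(n)}(z-n).$$

We first estimate $Z=(z-n)\cdot(z-n)-\Omega(n)^2$, using $\Omega(n)\le|n|/2$. If $|n|\le100|z|$, then $|\sqrt Z|\le C|z|$. Otherwise the real part of $Z$ is at least $|n|^2/2$ and $|\Im Z|\le3|n||y|$, so that $|\Im\sqrt Z|\le3|y|$. Hence the series converges locally uniformly and $|F(z)|\le e^{C|z|}$.

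If $x\in\R^d$ and $|x-n|\le\Omega(n)$, then $\Omega(n)\le2\Omega(x)$. It follows that
\begin{equation}\label{Fup}
|F|\le e^{2\Omega}\qquad\text{on }\R^d .
\end{equation}

Finally, take the $\xi_n$ independent and uniformly distributed on the circle. Conditionally on all the phases but $\xi_n$, the value $F(n)$ is uniformly distributed on a circle of radius $\alpha_n\cosh\Omega(n)$. So the event $|F(n)|<\alpha_n^2\cosh\Omega(n)$ has probability at most $\alpha_n$. We can therefore fix the phases so that
\begin{equation}\label{Flow}
|F(n)|\ge\tfrac12\alpha_n^2e^{\Omega(n)}\qquad\text{for all }n\in\Z^d .
\end{equation}

\subsection{Proof of Theorem \ref{th:B}}
Let $\sigma_1=\min(1,\sigma(\Omega)/5)$, and let $\Psi\in PW_{\sigma_1}$ be a nonzero Schwartz function. Let $f$ be a nonzero band-limited function with $|f|\le e^{-\Omega}$. By \eqref{Fup}, $f^2\Psi$ and $Ff^2\Psi$ are entire functions of exponential type that decrease rapidly on $\R^d$. They are thus Fourier transforms of functions in $C_c^\infty(\R^d)$, which proves (1).

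Suppose now that $F=\hat\mu/\hat\nu$, with $\nu$ supported in a ball of radius $\sigma_1$. Translating $\mu$ and $\nu$, we may assume that the ball is centred at $0$. Then $g=\hat\nu\Psi$ is a nonzero element of $PW_{2\sigma_1}$, and $Fg=\hat\mu\Psi$ decreases rapidly. By \eqref{Flow},
$$|g(n)|\le C_g\,\alpha_ne^{-\Omega(n)},\qquad n\in\Z^d .$$
Fix $x\in\R^d$, and let $A=\Omega(x)$ and $G=g\,\Phi_A(\cdot-x)$. Then $G\in PW_3\subset PW_\pi$, so Shannon's sampling formula gives $|G(x)|\le\sum_n|G(n)|$. If $|n-x|\le A$, then $\Omega(n)\ge A/2$ and $|G(n)|\le C_g\alpha_ne^{A/2}$. If $|n-x|>A$, then $|G(n)|\le C_g\alpha_n$. Hence $|g(x)|\cosh A\le C_ge^{A/2}$, so that
$$|g|^2\le4C_g^2e^{-\Omega}\qquad\text{on }\R^d .$$
Since $g^2\in PW_{4\sigma_1}$ and $4\sigma_1<\sigma(\Omega)$, this is impossible. \qed

\section{The multiplier theorem above the critical regularity}
The proof of Theorem \ref{th:C} has three steps. We extract from one multiplier a bounded increasing sequence of seminorms, whose increments dominate the logarithmic integrals of $\Omega$ along rays. We replace these seminorms by arbitrarily small ones without decreasing the increments. We then build a new multiplier from the small seminorms. On the line the second step is a mere subtraction. For $d\ge2$ a difference of seminorms need not be convex, and this step is the main difficulty. We start with it.

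\subsection{An inequality for nested convex bodies}
For a compact convex set $K$, we denote by $h_K$ its support function, by $|K|$ its volume, and by $S_K$ its surface area measure on $\Sp$ (see \cite{Sch}). The unit ball is $B$. We set $\gamma=2^{1-d}$.

The proof below integrates Morse inequalities over a family of linear perturbations. Integrals of Hessian determinants over sets of fixed index also appear in Demailly's holomorphic Morse inequalities \cite{Dem} and in \v Sver\'ak's quasiconvex functions \cite{Sv}.

\begin{prop}\label{p:morse}
Let $K_0\subset\dots\subset K_m$ and $Q_0\subset\dots\subset Q_{m-1}$ be compact convex subsets of $B$ containing $0$. Assume that $h_{K_m}-h_{K_0}\le\eps\le1$ on $\Sp$. Then
\begin{equation}\label{morse}
\sum_{k=0}^{m-1}\int_\Sp(h_{K_{k+1}}-h_{K_k})\,dS_{Q_k}\le C\eps^\gamma ,
\end{equation}
with $C$ independent of $m$.
\end{prop}
\begin{proof}
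Let $n=d-1$. For a smooth $1$-homogeneous function $G$, we view $D^2G(\theta)$ as a quadratic form on the $n$-dimensional space $\theta^\perp$.

\emph{Step 1: a path of smooth bodies.} Surface area measures depend weakly continuously on the body. By averaging over small rotations and adding small balls, we may thus assume that all support functions are smooth with $D^2h>0$, and that both sequences increase strictly on $\Sp$. The bounds in the hypotheses change by an arbitrarily small amount. We add $2B$ to every $K_k$, which does not affect \eqref{morse}. We also let $Q_{-1}$ be a small ball centred at $0$ inside $Q_0$, and $Q_m=2B$.

Interpolate linearly, in unit time steps, the support functions of the pairs
$$(K_0,Q_{-1}),\ (K_0,Q_0),\ (K_1,Q_0),\ (K_1,Q_1),\ \dots,\ (K_m,Q_{m-1}),\ (K_m,Q_m).$$
This gives a path $(h_t,g_t)$ for $0\le t\le T=2m+1$. On each step, one of $\dot h,\dot g$ is positive on $\Sp$ and the other vanishes. Define $D_i$ and $A_i$ by
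$$\det(D^2h_t+\eta D^2g_t)=\sum_{i=0}^n\eta^iD_i,\qquad A_i=\iint\dot h\,D_i,$$
where double integrals are over $[0,T]\times\Sp$. The left-hand side of \eqref{morse} is $A_n$. The volume of a body with support function $h_t$ has derivative $\int_\Sp\dot h\det D^2h_t$. Applying this to $h_t$ and to $h_t+g_t$, we get
\begin{equation}\label{vol}
A_0\le C\eps,\qquad\sum_{i=0}^n\iint(\dot h+\dot g)D_i\le C .
\end{equation}

\emph{Step 2: pointwise estimates.} Fix $0<\eta\le1$ and $1\le r\le n$, and let $G_t=h_t-\eta g_t$. Let $J_i=|\det D^2G_t|$ where $D^2G_t$ has exactly $i$ negative eigenvalues, and $J_i=0$ elsewhere. Put $D_{n+1}=J_{n+1}=0$. We claim that
\begin{equation}\label{alg}
J_i\le\eta^iD_i,\qquad\eta^rD_r\le C\big(J_r+\eta^{r-1}D_{r-1}+\eta^{r+1}D_{r+1}\big).
\end{equation}
Let $0<\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $D^2h_t$ relative to $D^2g_t$. Up to the common factor $\det D^2g_t$, we have $\det D^2G_t=\prod_l(\lambda_l-\eta)$ and
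$$\lambda_{i+1}\cdots\lambda_n\le D_i\le C\lambda_{i+1}\cdots\lambda_n .$$
This gives the first inequality. For the second, there are three cases. If $\lambda_r\ge\eta/2$, then $\eta D_r\le CD_{r-1}$. If $r<n$ and $\lambda_{r+1}\le2\eta$, then $D_r\le C\eta D_{r+1}$. In the remaining case $D^2G_t$ has index $r$ and $\eta^rD_r\le CJ_r$.

\emph{Step 3: Morse theory.} We prove that
\begin{equation}\label{top}
\iint\dot h\,(J_r-J_{r-1}-J_{r+1})\le\eta\iint\dot g\,J_r .
\end{equation}
For $\xi\in\R^d$, let
$$X_t=\{\theta\in\Sp:\ G_t(\theta)<\xi\cdot\theta\},\qquad\phi(t)=\tilde b_r(X_t)-\tilde b_{r-1}(X_t),$$
where the $\tilde b_i$ are the reduced Betti numbers. (For the empty set, only $\tilde b_{-1}=1$ is nonzero.) The functions $G_0$ and $G_T$ are convex, so $X_0$ and $X_T$ are empty or contractible. Hence $\phi(0)=\phi(T)=0$.

Consider a step $[l,l+1]$. There $\dot G$ is independent of $t$ and has a constant sign $\pm$. With $F(\theta)=(G_l(\theta)-\xi\cdot\theta)/|\dot G(\theta)|$, we have
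$$G_t(\theta)-\xi\cdot\theta=|\dot G(\theta)|\,\big(F(\theta)\pm(t-l)\big),$$
so $X_t=\{F<\mp(t-l)\}$. A point $\theta$ is a critical point of $F$ at the level $\mp(t-l)$ exactly when $\nabla G_t(\theta)=\xi$. The Hessian of $F$ is then $D^2G_t(\theta)/|\dot G(\theta)|$. The map $(t,\theta)\mapsto\nabla G_t(\theta)$ has Jacobian $|\dot G\det D^2G_t|$, because $\theta\cdot\nabla\dot G=\dot G$. By Sard's theorem, for almost every $\xi$ the two extreme levels are regular and the critical points between them are nondegenerate. If $n_i^l(\xi)$ is the number of those of index $i$, the area formula gives
\begin{equation}\label{area}
\int_{\R^d}n^l_i(\xi)\,d\xi=\int_l^{l+1}\!\!\int_\Sp|\dot G|\,J_i .
\end{equation}

Up to homotopy, the larger of the sets $X_l,X_{l+1}$ is obtained from the smaller by attaching $n_i^l$ cells of dimension $i$ for each $i$ \cite[\S3]{Mil}. Attaching an $i$-cell either raises $\tilde b_i$ by one or lowers $\tilde b_{i-1}$ by one. So it changes $\tilde b_r-\tilde b_{r-1}$ by $+1$ if $i=r$, by $0$ or $-1$ if $i=r\pm1$, and by $0$ otherwise. Consequently,
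\begin{align*}
\phi(l)-\phi(l+1)&\ge n^l_r-n^l_{r-1}-n^l_{r+1}&&\text{if }\dot h>0\text{ on }[l,l+1],\\
\phi(l+1)-\phi(l)&\le n^l_r&&\text{if }\dot g>0\text{ on }[l,l+1].
\end{align*}
The increments of $\phi$ add up to zero. Summing over $l$, integrating in $\xi$ and using \eqref{area}, we obtain \eqref{top}.

\emph{Step 4: induction on $r$.} Combining \eqref{alg}, \eqref{top} and \eqref{vol} gives $\eta^rA_r\le C(\eta^{r-1}A_{r-1}+\eta^{r+1})$, that is,
$$A_r\le C(A_{r-1}/\eta+\eta).$$
Taking $\eta=\eps^{2^{-r}}$, we get $A_r\le C\eps^{2^{-r}}$ successively for $r=1,\dots,n$.
\end{proof}

\begin{prop}\label{p:shrink}
Let $p_0\le p_1\le\cdots$ be seminorms on $\R^d$, uniformly bounded on $\Sp$, and let $\tau>0$. Then there are $j_0$ and seminorms $\tilde p_j\le\tau|\cdot|$, for $j\ge j_0$, such that
$$\tilde p_{j+1}-\tilde p_j\ge p_{j+1}-p_j .$$
\end{prop}
\begin{proof}
We may assume that $p_j\le|\cdot|$. The sequence is monotone and equi-Lipschitz, so it converges uniformly on $\Sp$. Given $\eps\in(0,1]$, choose $j_0$ such that $p_j-p_{j_0}\le\eps$ on $\Sp$ for all $j$. By the Arzel\`a--Ascoli theorem and a diagonal argument, it suffices to construct $\tilde p_{j_0},\dots,\tilde p_m\le C\eps^\gamma|\cdot|$ for each $m$.

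Let $\beta_j=p_{j+1}-p_j$ and $\Lambda=c_1\eps^{-\gamma}$, with $c_1$ small. Define, backwards in $j$,
$$Q_m=B,\qquad Q_j=\{\xi:\ \xi\cdot\theta\le h_{Q_{j+1}}(\theta)-\Lambda\beta_j(\theta)\text{ for all }\theta\in\Sp\}.$$
These sets are symmetric, convex and nested. If they are nonempty, then $\tilde p_j=h_{Q_j}/\Lambda$ solves our problem. We show by downward induction that $|Q_k|\ge|B|/2$.

Suppose that $|Q_{k+1}|\ge|B|/2$. Since $Q_{k+1}\subset B$ is symmetric and convex, it contains $2c_2B$ for some $c_2=c_2(d)>0$. As $\Lambda\beta_k\le c_1$ on $\Sp$, we get $Q_k\supset c_2B$ if $c_1\le c_2$. For $j\ge k$, the body $Q_j$ is the Wulff shape of the positive continuous function $h_{Q_{j+1}}-\Lambda\beta_j$. Its support function therefore equals that function $S_{Q_j}$-almost everywhere \cite[Section 7.5]{Sch}. Minkowski's first inequality gives
$$|Q_j|^{1-1/d}|Q_{j+1}|^{1/d}\le\frac1d\int h_{Q_{j+1}}dS_{Q_j}=|Q_j|+\frac\Lambda d\int\beta_j\,dS_{Q_j}.$$
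We divide by $|Q_j|^{1-1/d}$, sum over $j$, and apply Proposition \ref{p:morse} to the bodies with support functions $p_j$:
$$|B|^{1/d}-|Q_k|^{1/d}\le C\Lambda\sum_{j=k}^{m-1}\int\beta_j\,dS_{Q_j}\le Cc_1 .$$
For $c_1$ small enough, this gives $|Q_k|\ge|B|/2$.
\end{proof}

\subsection{From a multiplier to seminorms}\label{ss:semi}
Let $\Omega$ be as in Theorem \ref{th:C}, and let $f$ be a nonzero band-limited function with $|f|\le e^{-\Omega}$. Since $\Omega$ is Lipschitz, we can translate $f$ and multiply it by a constant so that $f(0)\ne0$. Replacing $f$ by $f(z)f(-z)$ and $\Omega$ by $\Omega(x)+\Omega(-x)$, we may assume that both are even. Let $L>0$ be a Lipschitz constant of $\Omega$, and set
$$\Omega_1=\Omega/L,\qquad u=L^{-1}\log|f|+|y| .$$
Then $\Omega_1$ is $1$-Lipschitz, $u$ is even and psh, $u\le-\Omega_1$ on $\R^d$, and $u\le A|y|$ for some $A$. Here and in Subsection \ref{ss:C}, constants may depend on $\Omega$ and $f$.

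For $\theta\in\Sp$, define
$$I_{a,b}(\theta)=\int_a^b\frac{\Omega_1(t\theta)}{t^2}dt,\qquad
M_R(\theta)=\sup\Big\{\frac{u(x+it\theta)}t:\ t>0,\ |x+it\theta|\le R\Big\}.$$
The function $M_R$ is even, at most $A$, and nondecreasing in $R$. For $R$ larger than some $R_1$ it is positive, because the mean of $u(\zeta\theta)$ on $|\zeta|=R$ is at least $u(0)+2R/\pi$. The second point of the next lemma is a local version of the convexity of indicator functions (see \cite[Section 16.2]{Hor}).

\begin{lem}\label{l:M}
\begin{enumerate}
\item If $0<r\le a<b\le R/4$, then $M_R-M_r\ge\frac1{4\pi}(I_{a,b}-r/a)$ on $\Sp$.
\item If $R\ge\max(64r,R_1)$, there is a seminorm $\varpi$ such that, on $\Sp$,
$$M_r\le\varpi\le M_R+6A(r/R)^{2/3}.$$
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $|x+it\theta|\le r$ and $t>0$. The function $u(x+\zeta\theta)-M_R(\theta)\Im\zeta$ is subharmonic and nonpositive in the upper half-disc of radius $\varrho=R/2$. At a point $\lambda\in[a,b]$ it is at most $r-\Omega_1(\lambda\theta)$. The harmonic measure of the half-disc, seen from $it$, has density
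$$\frac t\pi\Big(\frac1{\lambda^2+t^2}-\frac{\varrho^2}{\varrho^4+\lambda^2t^2}\Big)\ge\frac t{4\pi\lambda^2}$$
at such a point. The claim follows.

(2) Let $\eta=(r/R)^{2/3}\le1/16$ and $\varrho=r/\eta=R\sqrt\eta$. Fix $z_0=x_0+iy_0$ with $|z_0|\le r$, and set
$$\Phi(y)=\sup_{x\in\R^d}\Big[u^+(x+iy)+\frac{4A\varrho}{R^2}\big(|y|^2-|x-x_0|^2\big)\Big].$$
The bracket is psh, so $\Phi$ is convex by the three lines theorem. Moreover $\Phi\ge0$ and $\Phi(0)=0$. Treating separately $|x-x_0|\le R/2$ and $|x-x_0|>R/2$, we find
$$\Phi(\varrho\theta)\le\varrho\,(M_R(\theta)+4A\eta),\qquad\theta\in\Sp .$$
Let $\xi=\xi(z_0)$ be a subgradient of $\Phi$ at $y_0$. The subgradient inequality at $0$ gives $u(z_0)\le\Phi(y_0)\le\xi\cdot y_0$. At $\varrho\theta$ it gives $\xi\cdot\theta\le M_R(\theta)+4A\eta+\eta|\xi|$. Hence $|\xi|\le2A$, and then $\xi\cdot\theta\le M_R(\theta)+6A\eta$. We take $\varpi(y)=\sup_{z_0}|\xi(z_0)\cdot y|$.
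\end{proof}

We now use $(H_s)$ to group the dyadic scales into long blocks. For $k\ge1$, let
$$\mu_k=\sup_{2^k\le r\le2^{k+1}}\frac{\|\Omega_1(r\,\cdot)\|_{C^0(\Sp)}}r,\qquad
\kappa_k=\sup_{2^k\le r\le2^{k+1}}\frac{\|\Omega_1(r\,\cdot)\|_{C^2(\Sp)}}r .$$
Since $\Omega_1$ is Lipschitz, it exceeds $c\mu_k2^k$ on some ball of radius $c\mu_k2^k$ contained in $\{2^k\le|x|\le2^{k+2}\}$. Thus $\mu_k^{d+1}\le C\int_\Sp I_{2^k,2^{k+2}}$. By Lemma \ref{l:M}(1), $I_{1,\infty}$ is bounded on $\Sp$, so $(\mu_k)\in\ell^{d+1}$. Interpolation with $(H_s)$ gives $\kappa_k\le C\mu_k^{1-2/s}$. As $s>2$, the sequence $\lambda_k=\sqrt{\kappa_k}+1/k$ belongs to $\ell^q$ for some finite $q$.

Since $\lambda_k\to0$ and $\sum\lambda_k=\infty$, there are integers $k_0<k_1<\cdots$ such that $1\le\sum_{k_j\le k<k_{j+1}}\lambda_k\le2$ for all $j$. By H\"older's inequality, $\sum_j(k_{j+1}-k_j)^{1-q}<\infty$. We set
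$$r_j=2^{k_j},\qquad s_j=\sqrt{r_jr_{j+1}},\qquad\eps_j=\frac{r_j}{s_j}=\frac{s_j}{r_{j+1}}=2^{-(k_{j+1}-k_j)/2}.$$
Then
\begin{equation}\label{blocks}
\sum_j\eps_j^{2/3}<\infty,\qquad\sum_{k_j\le k<k_{j+1}}\kappa_k\longrightarrow0\quad\text{as }j\to\infty .
\end{equation}

Let $I_j=I_{r_j/2,\,4r_{j+1}}$. For large $j$, Lemma \ref{l:M}(2) gives seminorms $\varpi_j$ with $M_{16r_j}\le\varpi_j\le M_{s_j}+C\eps_j^{2/3}$. Lemma \ref{l:M}(1), with $r=s_{j-1}$ and $R=16r_{j+1}$, then gives
$$4\pi(\varpi_{j+1}-\varpi_{j-1})\ge I_j-C\eps_{j-1}^{2/3}\qquad\text{on }\Sp .$$
For $C'$ large, the seminorms $p_j=4\pi(\varpi_{j-1}+\varpi_j)+C'\sum_{i\le j-2}\eps_i^{2/3}|\cdot|$ are uniformly bounded on $\Sp$ and satisfy, for large $j$,
\begin{equation}\label{chain}
p_{j+1}-p_j\ge I_j+\eps_{j-1}\qquad\text{on }\Sp .
\end{equation}

\subsection{Preparing the weight along a ray}
The radial direction is handled by the following lemma. It is a one-sided variant of Nazarov's lemma \cite{MNH}, and we prove it by an energy argument in the spirit of \cite{BM}. Its constants are numerical.

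\begin{lem}\label{l:1D}
Let $0<\tau\le1$, and let $a<b$ be powers of $2$. Let $g\ge0$ be an even $1$-Lipschitz function on $\R$ with $J=\int_{a/2}^{4b}g(t)t^{-2}dt\le\tau^2$. There is an even function $V$ on $\C$ such that $C\tau|\Im\zeta|-V$ is subharmonic, $0\le V\le C\tau b$, $V(t)\ge g(t)$ for real $t$ with $a\le|t|\le b$, and
$$V(\zeta)\le\frac{CJ}\tau|\Im\zeta|\ \text{ if }|\zeta|\le\frac a8,\qquad V(\zeta)\le C\tau|\Im\zeta|\ \text{ if }|\zeta|\ge8b .$$
\end{lem}
\begin{proof}
Since $g$ is $1$-Lipschitz and $J\le\tau^2$, we have $g(t)\le C\tau t$ on $[a/2,2b]$. For $a\le2^k<b$, let $g_k(t)=\chi(2^{-k}t)g(t)$. This function is $C$-Lipschitz. It is bounded by $\phi_k(t)=C\tau2^k\tilde\chi(2^{-k}t)$, where $\tilde\chi\ge0$ is a fixed smooth even function, equal to $1$ on $\supp\chi$ and supported in $\{1/4\le|t|\le8\}$.

Let $|D|$ be the Fourier multiplier with symbol $|\xi|$, and choose $\tau_1=C\tau\ge\tau$ such that $|D|\phi_k\ge-\tau_1$. Let $v_k$ be the minimizer of
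$$\mathcal J(v)=\frac1{4\pi}\iint_{\R^2}\frac{(v(t)-v(t'))^2}{(t-t')^2}\,dt\,dt'+\tau_1\int v=\frac12\langle|D|v,v\rangle+\tau_1\int v$$
on $\{v\in H^{1/2}(\R):g_k\le v\le\phi_k\}$. It is even, by uniqueness.

Let $v=v_k+\psi$, where $\psi\ge0$ is a test function. The double integral formula gives
$$\mathcal J(\min(v,\phi_k))+\mathcal J(\max(v,\phi_k))\le\mathcal J(v)+\mathcal J(\phi_k).$$
By convexity and $|D|\phi_k+\tau_1\ge0$, we have $\mathcal J(\max(v,\phi_k))\ge\mathcal J(\phi_k)$. Hence $\mathcal J(v)\ge\mathcal J(\min(v,\phi_k))\ge\mathcal J(v_k)$. It follows that $|D|v_k\ge-\tau_1$.

Next, $|g_k(t)-g_k(t')|\le\min\big(C|t-t'|,\max(g_k(t),g_k(t'))\big)$, which implies $\mathcal J(g_k)\le C\int g_k$. Therefore $\int v_k\le C\tau^{-1}\int g_k$, and
$$\sum_k4^{-k}\int v_k\le CJ/\tau\le C\tau .$$
Outside $\{2^{k-3}\le|t|\le2^{k+4}\}$ we have
$$|D|v_k(t)=-\frac1\pi\int\frac{v_k(t')}{(t-t')^{2}}dt'\ge-C4^{-k}\int v_k .$$
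So $v_*=\sum_kv_k$ satisfies $|D|v_*\ge-C\tau$ on $\R$.

The Laplacian of $C\tau|\Im\zeta|-Ev_*$ is the nonnegative measure $2(C\tau+|D|v_*)$ carried by $\R$. Let $V=Ev_*$ off $\R$, and define $V$ on $\R$ as the limit of its means over small discs. Then $C\tau|\Im\zeta|-V$ is subharmonic. The bounds follow from \eqref{E}, because $\sum g_k\le v_*\le\sum\phi_k$ and $v_*$ is supported in $\{a/4\le|t|\le4b\}$.
\end{proof}

\subsection{Proof of Theorem \ref{th:C}}\label{ss:C}
We keep the notation of Subsection \ref{ss:semi} and fix $0<\tau\le1$. Constants do not depend on $\tau$ or $j$. By \eqref{chain} and Proposition \ref{p:shrink}, there are seminorms $\tilde p_j\le\tau^2|\cdot|$, defined for large $j$, with
\begin{equation}\label{chain2}
\tilde p_{j+1}-\tilde p_j\ge I_j+\eps_{j-1}\qquad\text{on }\Sp .
\end{equation}
In particular $I_j\le\tau^2$. We take $j$ so large that also $\eps_{j-1}\le1/8$ and $\sum_{k_j\le k<k_{j+1}}\kappa_k\le\tau$.

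If $G\ge0$ is a $C^2$ function of one variable, then $G(t)\le G(t)+G(-t)\le2G(0)+t^2\|G''\|_\infty$. We apply this along great circles and use that $\Omega_1$ is even. For every $\theta\in\Sp$, this gives
\begin{equation}\label{freeze}
\Omega_1(x)\le2\Omega_1(|x|\theta)+C_1\kappa_k2^kq_\theta(2^{-k}x),\qquad2^k\le|x|\le2^{k+1}.
\end{equation}

Choose a finite set $\Theta_j\subset\Sp$ such that for each $\theta'\in\Sp$, some $\theta\in\Theta_j$ satisfies
\begin{equation}\label{net}
|\theta-\theta'|\le\eps_{j-1},\qquad I_j(\theta)\le I_j(\theta')+\eps_{j-1}.
\end{equation}
For $\theta\in\Theta_j$, let $V_{j,\theta}$ be given by Lemma \ref{l:1D} with $g(t)=\Omega_1(t\theta)$, $a=r_j$ and $b=r_{j+1}$. As in the radial case \cite{Vas,Berg}, we lift even functions from $\C$ to $\C^d$ through $\zeta=\sqrt{z\cdot z}$. An even subharmonic function of $\zeta$ is a subharmonic function of $\zeta^2$, hence a psh function of $z$. Define
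$$W_j(z)=\max_{\theta\in\Theta_j}\Big[-2V_{j,\theta}(\zeta)-C_1\sum_{k_j\le k<k_{j+1}}\kappa_k2^kEq_\theta(2^{-k}z)\Big]\le0 .$$
By Lemmas \ref{l:E} and \ref{l:1D}, $\rho+W_j$ is psh for $\rho=C\tau(|\Im\zeta|+|y|)$. By \eqref{sqrt}, $\rho\le C\tau|y|$. By \eqref{freeze},
$$W_j(x)\le-\Omega_1(x)\qquad\text{for real }x\text{ with }r_j\le|x|\le r_{j+1}.$$

Let $|z|\le s_{j-1}=\eps_{j-1}r_j$. If $y=0$, then $W_j(z)=0$. Otherwise, choose $\theta$ as in \eqref{net} for $\theta'=\hat y$. Since $|\zeta|\le|z|$, Lemma \ref{l:1D}, \eqref{sqrt}, \eqref{qth} and \eqref{chain2} give
$$W_j(z)\ge-\frac C\tau\big(I_j(\hat y)+\eps_{j-1}\big)|y|\ge\frac{C_2}\tau\big(\tilde p_j(y)-\tilde p_{j+2}(y)\big).$$

Let $|z|\ge16r_{j+1}$. Either $|y|\ge|z|/2$, or $|\zeta|^2\ge|x|^2-|y|^2\ge|z|^2/2$. In both cases Lemma \ref{l:1D} gives $V_{j,\theta}(\zeta)\le C\tau|y|$. Together with \eqref{Eest}, this shows that $W_j(z)\ge-C\tau|y|$.

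We apply Lemma \ref{l:glue} twice, once to the even indices $j$ and once to the odd ones. We use the radii $s_{j-1}$ and $16r_{j+1}$, the seminorms $C_2\tilde p_j/\tau$, and $C\tau$ in place of $\tau$. The ratios of radii in that lemma are $16r_{j-1}/s_{j-1}=16\eps_{j-1}$, which are square summable by \eqref{blocks}. The sum of the two resulting functions is a psh function $\tilde u\le C\tau|y|$ with $\tilde u(0)=0$ and $\tilde u\le-\Omega_1$ on $\R^d$ outside a ball. Lemma \ref{l:OT}, applied to $L\tilde u$, gives $\sigma(\Omega)\le C\tau$. Since $\tau$ is arbitrary, $\sigma(\Omega)=0$. \qed

\section{Additional remarks and perspectives}
\paragraph{\textbf{Regularity in Cohen's theorem.}}
Let $d=2$. The growth condition of \cite[Theorem 1.4]{Cohen} amounts to
$$\sum_k\sup_{\theta\in\Sp}\int_{2^k}^{2^{k+1}}\Omega(t\theta)t^{-2}dt<\infty .$$
The function $W$ of Proposition \ref{p:large} satisfies $W\le-E\omega$, by the Poisson inequality on the half-planes $x+\{\Im\lambda>0\}y$. Hence the integral of $\omega$ along any ray is $O(h/N)$. Now replace $\omega_k$ by $\sqrt{N_k}\,\omega_k$ in Subsection \ref{ss:A}. The new function $\Omega$ is Lipschitz, satisfies $(H_s)$ for all $s<2$, and satisfies the growth condition. However, for $f$ of any type, Proposition \ref{p:small} applies to $u(R_k\,\cdot)/(R_k\sqrt{N_k})$ when $k$ is large, so that $\sigma(\Omega)=+\infty$. Thus the three derivatives in Cohen's theorem cannot be replaced by fewer than two.

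\medskip
\paragraph{\textbf{Effective multipliers on the line.}}
Our lemmas also give a lower bound for every Lipschitz weight on $\R$, which complements the H\"older case treated in \cite{Lissy}. Let $\Omega\ge0$ be $1$-Lipschitz, let $0<\sigma\le1$, and let $R>0$ satisfy $\int_{|t|\ge R}\Omega(t)t^{-2}dt\le c\sigma^2$. Then there is $f\in PW_\sigma$ with
$$|f|\le e^{-\Omega},\qquad|f(0)|\ge c\,\sigma^2\exp\Big(-\max_{|t|\le4R}\Omega(t)\Big).$$
To see this, apply Lemma \ref{l:1D} to $g(t)=\max(\Omega(t),\Omega(-t))$, with $a\in[2R,4R]$ and $\tau$ a small multiple of $\sigma$. The subharmonic functions constructed there decrease as $b\to\infty$ and vanish at $0$. Lemma \ref{l:OT} applies to their limit.

\medskip
\paragraph{\textbf{Open questions.}}
We do not know whether (A) holds under $(H_2)$. The counterexample comes very close to this condition. Indeed, $\|\omega_k\|_{C^2}$ does not depend on $R_k$, and the $R_k$ may be chosen to grow as fast as we like, so $r^{-1}\|\Omega(r\,\cdot)\|_{C^2(\Sp)}$ can be made to grow arbitrarily slowly. It would also be interesting to find the best exponent in Proposition \ref{p:morse}, and to describe the critical type of a general Lipschitz weight in geometric terms.

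\end{document}
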